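\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{The classification of CMC foliations of $\R^3$ with a singular set of zero length, and spherical leaves in $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
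Let $\cS$ be a closed set of zero one-dimensional Hausdorff measure. We prove that the leaves of any weak CMC foliation of $\R^3-\cS$ lie in planes and round spheres. Meeks, P\'erez and Ros obtained this when $\cS$ is countable. We also prove, in every dimension, that the non-minimal leaves of a weak CMC foliation of $\R^{n+1}-\cS$ lie in round spheres, which form at most two nested families. Both results fail when $\cS$ is a line.
\end{abstract}

\section{Introduction.}

A \emph{CMC foliation} is a codimension-one foliation in which each leaf has constant mean curvature, the constant being allowed to depend on the leaf. This paper asks how large a closed set $\cS$ must be before its complement in Euclidean space carries a CMC foliation with a non-spherical, non-minimal leaf. Concentric spheres foliate the complement of a point, and so do the spheres tangent to a plane at that point, together with the plane. Coaxial cylinders foliate the complement of a line.

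Meeks, P\'erez and Ros \cite[Theorems 1.1 and 6.1]{MPR} proved that only planes and spheres occur in $\R^3$ when $\cS$ is countable. We extend their theorem to all closed sets of zero length. Like them, we work with \emph{weak} CMC foliations, whose leaves may touch without crossing (Definition~\ref{def:weak}).

\begin{theorem}\label{thm:R3}
Let $\cS\subset\R^3$ be closed with $\cH^1(\cS)=0$, and let $\cF$ be a weak CMC foliation of $\R^3-\cS$. Then each leaf of $\cF$ lies in a plane or in a round sphere. Moreover, $\cF$ extends to a weak CMC foliation of the complement of at most two points.
\end{theorem}

The part of this statement that concerns non-minimal leaves holds in all dimensions.

\begin{theorem}\label{thm:Rn}
Let $n\ge2$, let $\cS\subset\R^{n+1}$ be closed with $\cH^1(\cS)=0$, and let $\cF$ be a weak CMC foliation of $\R^{n+1}-\cS$. Then:
\begin{enumerate}
\item Each non-minimal leaf lies in a round sphere.
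\item These spheres form at most two nested families. Each family shrinks to a point of $\cS$, and the balls that it bounds exhaust an open half-space or all of $\R^{n+1}$.
\item Each minimal leaf that is properly embedded in $\R^{n+1}-\cS$ lies in an area-minimizing boundary, and hence in a hyperplane if $n\le6$.
\end{enumerate}
\end{theorem}

The hypothesis on $\cS$ is optimal among conditions on Hausdorff measure, for every $n$: the cylinders $\mathbb S^{n-1}(r)\times\R$ have a singular set of locally finite length. The bound $n\le6$ is also optimal, because the Simons cone is a leaf of a minimal foliation of $\R^8-\{0\}$ \cite{BDG,HS}. We do not know whether properness can be dropped from item 3 when $3\le n\le6$, and we do not treat the ambient sphere $\mathbb S^3$, which is also covered in \cite{MPR}.

For $\cS=\emptyset$, Theorem~\ref{thm:R3} is due to Meeks \cite{Me}. The minimality of the leaves of a CMC foliation of all of $\R^{n+1}$ was proved for $n\le4$ in \cite{MPR2}. Sampaio and da Silva \cite{SS} recently proved it for smooth foliations in every dimension, and deduced flatness for $n\le6$; see also \cite{SS2}. Those results allow no singularities. As far as we know, Theorem~\ref{thm:Rn} is new for $n\ge3$ even when $\cS$ is a point. The condition $\cH^1(\cS)=0$ is the one in the Fundamental Singularity Conjecture of Meeks, P\'erez and Ros on minimal laminations (see \cite{MP}). Theorem~\ref{thm:R3} confirms that conjecture for foliations.

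The argument in \cite{MPR} starts at an isolated point of $\cS$, and our sets need not have one. We keep from \cite{MPR} the idea of growing a family of spheres from a singular point, but we produce the spheres differently. We first show that the mean curvature $H$ is monotone across the leaves. The sets $\{H>t\}$ are then calibrated by the unit normal field. Once their boundaries are known to have constant mean curvature \emph{across} $\cS$, the Alexandrov theorem of Delgadino and Maggi \cite{DM} applies to them. The main difficulty is that these boundaries might have infinite area near $\cS$. For $n\ge3$, a potential-theoretic argument in the manner of Harvey and Lawson \cite{HL} rules this out. For $n=2$ the set $\cS$ may have positive capacity on a leaf, and we use instead a blow-up at a location where a cover of the singular set is most economical.

Section~\ref{sec:mono} proves the monotonicity of $H$. Section~\ref{sec:adm} studies calibrated families of level sets and finds the spheres. Sections~\ref{sec:high} and~\ref{sec:three} extend the level sets across $\cS$, for $n\ge3$ and for $n=2$ respectively. Section~\ref{sec:end} deals with the minimal leaves and proves the two theorems.

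Throughout, mean curvature is the \emph{sum} of the principal curvatures, $B(x,r)$ is an open ball, $|E|$ is Lebesgue measure and $P$ is perimeter. The positive constants $C,c$ may change from line to line. We use standard facts on sets of finite perimeter and on varifolds from \cite{Ma,Si}.

\section{Weak CMC foliations and monotonicity of the mean curvature.}\label{sec:mono}

\begin{definition}\label{def:weak}
A \emph{weak CMC foliation} of an open set $U\subset\R^{n+1}$ is a family of connected immersed hypersurfaces of constant mean curvature, called leaves, such that:
\begin{enumerate}
\item The leaves cover $U$ and have no boundary in $U$: a divergent path of finite length in a leaf leaves every compact subset of $U$.
\item Wherever two local sheets meet, one lies on one side of the other.
\item The second fundamental forms $A$ of the leaves are uniformly bounded on compact subsets of $U$.
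\end{enumerate}
\end{definition}

This is the notion used in \cite{MPR}. It includes all $C^2$ CMC foliations and, for $n=2$, all topological ones \cite[Section 3]{MPR}.

From now on $\cS$ and $\cF$ are as in Theorem~\ref{thm:Rn}, and $U=\R^{n+1}-\cS$. We use three consequences of $\cH^1(\cS)=0$.
\begin{description}
\item[(S1)] $\cS$ is totally disconnected. So each point has arbitrarily small open neighborhoods whose boundaries miss $\cS$.
\item[(S2)] A smoothly mapped closed $2$-disk misses $\cS$ after almost every translation. So $U$ is connected and simply connected.
\item[(S3)] For compact $K\subset\cS$ there are smooth functions $\chi_k$ with values in $[0,1]$, equal to $0$ near $K$ and to $1$ at distance $1/k$ or more from $K$, such that $\int(|\nabla\chi_k|+|\nabla^2\chi_k|)\to0$. Also $\int|\nabla\chi_k|\,d\mu\to0$ whenever $\mu(B(x,r))\le Cr^n$ for all small balls. These are the cutoffs of Harvey and Polking \cite{HP}, built from covers of $K$ with $\sum r_i^{n-1}\to0$.
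\end{description}

Each local sheet is a graph of locally uniform size over its tangent plane, with bounded Hessian. Since sheets do not cross, their tangent planes form a continuous field on $U$. By (S2) there is a continuous unit normal field $N$. We take mean curvatures with respect to $N$.

After a rotation, each point of $U$ has a neighborhood
\[
Q=\{(y,z): y\in\D,\ u_-(y)<z<u_+(y)\},
\]
which we call a \emph{box}, with the following properties. The set $\D\subset\R^n$ is a ball, the graphs of $u_\pm$ are sheets, and $N$ points upward. All sheets that meet $\ov Q$ are graphs over $2\D$ with uniformly bounded derivatives of every order. These graphs are analytic, so item 2 of the definition orders them totally. Those between $u_-$ and $u_+$ are the \emph{plaques}.

A limit $u$ of plaques is a plaque. Otherwise the plaques above $u$ would touch its graph along nested null sets, and so would those below. Countably many of these sets would then cover the graph, which is impossible. Since the plaques also cover $Q$, the number $\tau=\int_\D u$ parametrizes them by a closed interval. We write $u_\tau$ for the function, $P_\tau$ for its graph and $h(\tau)$ for its mean curvature.

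\begin{lemma}\label{lem:box}
The function $h$ is Lipschitz, and changes of the parameter $\tau$ between boxes are increasing and locally bi-Lipschitz. For almost every $\tau$ there is a smooth function $w\ge0$ on $P_\tau$ such that
\begin{equation}\label{eq:jac}
\Delta w+|A|^2w=h'(\tau),\qquad \int_{P_\tau}w=1,\qquad \int_Q g=\int d\tau\int_{P_\tau}gw\quad\text{for } g\in L^1(Q).
\end{equation}
\end{lemma}

\begin{proof}
For $\sigma<\tau$, the function $v=u_\tau-u_\sigma\ge0$ solves a uniformly elliptic equation $\dv(a\nabla v)=h(\tau)-h(\sigma)$, with coefficients bounded in every $C^k$. Fix a ball $\D'\subset\D$. Testing with a bump function in $\D'$ and integrating by parts twice gives $|h(\tau)-h(\sigma)|\le C\int_{\D'}v$. The Harnack and Schauder estimates then give
\[
\|v\|_{C^k(\ov\D)}\le C_k\int_{\D'}v\le C_k(\tau-\sigma).
\]
Thus $\tau-\sigma$ is comparable to the volume between the two plaques near any given point, which proves the first sentence.

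The curve $\tau\mapsto u_\tau$ is Lipschitz in each Sobolev space $W^{k,2}$, so it is differentiable almost everywhere. Let $w=\partial_\tau u_\tau/\sqrt{1+|\nabla u_\tau|^2}$ be the normal speed. The first formula in \eqref{eq:jac} is the linearized mean curvature equation. The second follows from the definition of $\tau$. The third follows by changing variables on each vertical line.
\end{proof}

Almost every point of $U$ lies on exactly one sheet. So the mean curvature of the leaves defines a function $H\in L^\infty_{\rm loc}(U)$.

\begin{proposition}\label{prop:mono}
In every box, $h$ is nondecreasing and takes each nonzero value at most once.
\end{proposition}

The computation below is a weak form of a divergence formula of Barbosa, Kenmotsu and Oshikiri \cite{BKO}, used as in \cite{SS} with the derivatives on the test function. For smooth foliations, Oshikiri observed that the sign of $N(H)$ is constant on each leaf (see \cite[Section 2]{SS}).

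\begin{proof}
By Lemma~\ref{lem:box}, the condition $\liminf_{\sigma\to\tau}\frac{h(\sigma)-h(\tau)}{\sigma-\tau}\le0$ depends only on the leaf that contains $P_\tau$. Fix $0<a<b$. Let $f$ equal $1$ on the leaves that satisfy this condition and have $a\le|H|\le b$, and $0$ on the others. If $0\le\vp\in C^2_c(Q)$ and $\Delta$ is the Laplacian of the leaves, then \eqref{eq:jac} gives
\[
\int f\,(\Delta\vp+|A|^2\vp)=\int f(\tau)h'(\tau)\Big(\int_{P_\tau}\vp\Big)d\tau\le0 .
\]
By a partition of unity, the left side is nonpositive for all $0\le\vp\in C^2_c(U)$. Since $|A|^2\ge H^2/n$, we obtain
\[
\frac{a^2}{n}\int f\vp\le\int f\,\big(n|\nabla^2\vp|+b|\nabla\vp|\big).
\]
By (S3) this extends to $0\le\vp\in C^2_c(\R^{n+1})$, and then to $\vp=\exp(-\sqrt{1+\ve^2|x|^2})$. For small $\ve$ it forces $f=0$ almost everywhere. Hence $h'>0$ almost everywhere on $\{h\neq0\}$. As $h$ is Lipschitz and $h'=0$ almost everywhere on $\{h=0\}$, the proposition follows.
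\end{proof}

For $t\ne0$, the union $L_t$ of the leaves with mean curvature $t$ is therefore properly embedded in $U$. It bounds the open set $E_t=\{H>t\}$, with inner normal $N$. In a box, $\frac{d}{d\tau}\int_{P_\tau}\vp=\int_{P_\tau}(N\cdot\nabla\vp-H\vp)w$. Integrating in $\tau$ gives
\begin{equation}\label{eq:calU}
\dv N=-H\ \text{ in }U,\qquad \int_{L_t}\vp=\int_{E_t}(H\vp-N\cdot\nabla\vp)\quad\text{for }\vp\in{\rm Lip}_c(U).
\end{equation}

\section{Admissible pairs.}\label{sec:adm}

We now isolate the structure that we shall extend across $\cS$. It is stated abstractly because we also need it for blow-up limits.

\begin{definition}
Let $\Omega\subset\R^{n+1}$ be open, let $H\in L^1_{\rm loc}(\Omega)$, and let $N$ be a measurable vector field with $|N|\le1$ and $\dv N=-H$. A set $E$ of locally finite perimeter in $\Omega$ is \emph{calibrated} if
\begin{equation}\label{eq:cal}
\int_{\partial^*E}\vp=\int_E(H\vp-N\cdot\nabla\vp)\qquad\text{for all }\vp\in{\rm Lip}_c(\Omega).
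\end{equation}
It is \emph{$t$-stationary} if its tangential divergence $\dv_E$ satisfies
\begin{equation}\label{eq:stat}
\int_{\partial^*E}\dv_EX=t\int_E\dv X\qquad\text{for all }X\in C^1_c(\Omega;\R^{n+1}).
\end{equation}
The pair $(H,N)$ is \emph{admissible} if $E_t=\{H>t\}$ is calibrated and $t$-stationary for a dense set of $t\in\R$.
\end{definition}

Let $\Sigma_+$ be the set of points of $\Omega$ near which $H$ is not essentially bounded above, and define $\Sigma_-$ likewise. Put
\[
\Sigma=\Sigma_+\cup\Sigma_-,\qquad Z=\Sigma_+\cap\Sigma_- .
\]
For a $t$-stationary set $E$, we write $\partial E$ for the support of its perimeter measure. The monotonicity formula gives
\begin{equation}\label{eq:dens}
P(E;B(x,r))\ge\omega_ne^{-|t|r}r^n\qquad\text{if }x\in\partial E,\ B(x,r)\subset\Omega .
\end{equation}
So $\partial E$ agrees with $\partial^*E$ up to an $\cH^n$-null set, and we take $E$ to be open with boundary $\partial E$.

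Mollifying $N$ shows that $\int_F(H\vp-N\cdot\nabla\vp)\le\int_{\partial^*F}\vp$ for $\vp\ge0$ and every set $F$ of locally finite perimeter. Hence a calibrated set $E$ satisfies
\begin{equation}\label{eq:min}
P(E;B)-\int_{E\cap B}H\le P(F;B)-\int_{F\cap B}H\qquad\text{if }E\triangle F\Subset B\Subset\Omega .
\end{equation}

\begin{lemma}\label{lem:cpt}
\begin{enumerate}
\item Suppose $H_k\to H$ in $L^1_{\rm loc}$ and $N_k\rightharpoonup N$. Suppose $E^k$ is calibrated by $(H_k,N_k)$ and $t_k$-stationary, with $E^k\to E$ in $L^1_{\rm loc}$ and $t_k\to t$. Then $E$ is calibrated and $t$-stationary, and $\partial E^k\to\partial E$ as varifolds, with multiplicity one.
\item A sequence of admissible pairs with $H_k$ bounded in $L^q_{\rm loc}$, $q>1$, has a subsequence that converges in this sense to an admissible pair.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\vp\ge0$, lower semicontinuity and the inequality preceding \eqref{eq:min} give
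\[
\int_{\partial^*E}\vp\le\lim\int_{\partial^*E^k}\vp=\int_E(H\vp-N\cdot\nabla\vp)\le\int_{\partial^*E}\vp .
\]
So $E$ is calibrated and the perimeter measures converge. Reshetnyak's continuity theorem gives varifold convergence, and \eqref{eq:stat} passes to the limit. This proves item 1. In particular, for an admissible pair \emph{all} the sets $\{H>t\}$ and $\{H\ge t\}$ are calibrated and $t$-stationary.

For item 2, \eqref{eq:cal} bounds the perimeters of the sets $\{H_k>t\}$ locally. Along a subsequence these sets converge for all rational $t$. Then $H_k$ converges locally in measure, and hence in $L^1_{\rm loc}$. Apply item 1 to each $t$ with $|\{H=t\}|=0$.
\end{proof}

Taking complements shows that $(-H,-N)$ is admissible whenever $(H,N)$ is. So every statement about $\Sigma_+$ has a counterpart for $\Sigma_-$.

Let $t>0$, $x\in\ov{E_t}$ and $B(x,3/t)\Subset\Omega$. Then
\begin{equation}\label{eq:lower}
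\int_{E_t\cap B(x,3/t)}H\ge c\,t^{-n}.
\end{equation}
This is clear if $B(x,1/t)\subset E_t$. Otherwise, combine \eqref{eq:dens} with \eqref{eq:cal} for a cutoff of slope $t$. By \eqref{eq:lower}, under the convergence of Lemma~\ref{lem:cpt}, limits of points of $\Sigma_+(H_k)$ belong to $\Sigma_+(H)$.

Call $F$ \emph{almost minimizing} if locally $P(F;B)\le P(F';B)+\Lambda|F\triangle F'|$ for some $\Lambda$ and all $F'$ with $F\triangle F'\Subset B$. By \eqref{eq:min}, calibrated sets are almost minimizing where $H$ is bounded. We shall use the following observation twice.
\begin{description}
\item[(O)] \emph{Let $t>0$, and let $F$ be $t$-stationary and almost minimizing, with $H\ge t$ on $F$. If $y\in F$ and $\ov B(y,2n/t)\subset\Omega$, then $\dist(y,\partial F)\le n/t$, and $\partial F$ is analytic near each point closest to $y$.}
\end{description}
Indeed, a ball $B\subset F$ satisfies $t|B|\le\int_BH\le P(B)$, so its radius is at most $(n+1)/t$. Hence there is a closest point $z$. The tangent cone at $z$ is minimizing and contains a half-space, so $z$ is a regular point. The principal curvatures at $z$ are at most $1/|y-z|$, and their sum is $t$.

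\begin{proposition}\label{prop:sup}
For an admissible pair, $|H|\le C(n)/\dist(\cdot,\Sigma\cup\partial\Omega)$ almost everywhere.
\end{proposition}

\begin{proof}
Put $\theta=1+\frac1{2n}$. We claim that there is $R_0=R_0(n)$ with the following property. If $t>0$, $x\in\ov{E_t}$ and $B(x,R_0/t)\Subset\Omega-\Sigma$, then this ball meets $E_{\theta t}$. Iterating the claim with $t,\theta t,\theta^2t,\dots$ shows that $\Sigma\cup\partial\Omega$ has a point within distance $C/t$ of $x$, which proves the proposition.

To prove the claim, scale so that $t=1$, and suppose that $H\le\theta$ on the ball. Let $V(R)=|E_1\cap B(x,R)|$, with $R\le R_0-7n$. By (O), each point of $E_1\cap B(x,R)$ lies on an inner normal segment of length at most $n$, before the first focal point. The Heintze--Karcher computation, as in Montiel and Ros \cite{MR}, gives
\[
V(R)\le P(E_1;B(x,R+n))\int_0^n\Big(1-\frac sn\Big)^nds=\frac n{n+1}\,P(E_1;B(x,R+n)).
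\]
By \eqref{eq:cal} with a cutoff of slope $\frac1{4n}$, the last perimeter is at most $(\theta+\frac1{4n})V(R+5n)$. Thus
\[
V(R)\le\frac{4n+3}{4n+4}\,V(R+5n).
\]
Also $V(3)\ge c$ by \eqref{eq:lower}. So $V$ grows exponentially, which contradicts $V(R)\le CR^{n+1}$ if $R_0$ is large.
\end{proof}

We shall use the following theorem of Delgadino and Maggi \cite[Theorem 1]{DM}: \emph{a bounded set of finite perimeter that is $t$-stationary in $\R^{n+1}$, with $t>0$, is a finite union of disjoint open balls of radius $n/t$.} It applies to $E_t\cap D$ whenever $D\Subset\Omega$ is open and $\partial D\cap\ov{E_t}=\emptyset$.

\begin{proposition}\label{prop:spheres}
Let $(H,N)$ be admissible, with $\Sigma$ totally disconnected, and let $p\in\Sigma_+$. For every $t>0$ with $\ov B(p,3n/t)\subset\Omega$, exactly one component $B_t(p)$ of $E_t$ has $p$ in its closure, and it is a ball of radius $n/t$. These balls are nested, and $B_t(p)\cap B_t(p')=\emptyset$ for $p\ne p'$.
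\end{proposition}

\begin{proof}
\emph{Step 1: the sets $\{H>t\}$ and $\{H\ge t\}$ are almost minimizing.}
Each point has a neighborhood $D\Subset\Omega$ with $\partial D\cap\Sigma=\emptyset$, so that $H$ is bounded near $\partial D$. For large $T>|t|$, the sets $\{H>T\}\cap D$ and $\{H<-T\}\cap D$ are finite unions of balls of radius $n/T$. On such a ball, with center $x_0$, replace $N$ by $\mp T(x-x_0)/n$ and $H$ by $\pm(n+1)T/n$. The upper sign is for $\{H>T\}$.

By \eqref{eq:cal} and the divergence theorem, this does not change the integral of $H\vp-N\cdot\nabla\vp$ over either union. So the new pair still satisfies $\dv N=-H$, and it still calibrates the two sets in question. The new $H$ is bounded on $D$, so \eqref{eq:min} proves Step 1.

\emph{Step 2: let $F$ be $\{H>t\}$ or $\{H\ge t\}$, and let $B=B(y,n/t)\subset F$ with $\ov B(y,2n/t)\subset\Omega$. Then $F=B$ in a neighborhood of $\ov B$.}
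By (O), $\partial F$ touches $\partial B$, and it is analytic at every contact point. The strong maximum principle shows that the contact set is open in $\partial B$. So it is all of $\partial B$, and Step 2 follows.

\emph{Step 3: continuation.}
Write $(t_0,\infty)$ for the range of $t$ in the statement. Let $t_1$ be the infimum of those $t>t_0$ for which $p$ has a neighborhood $D\Subset\Omega$ with $\partial D\cap\ov{E_t}=\emptyset$. This holds for large $t$. For $t>t_1$, the theorem of Delgadino and Maggi gives the ball $B_t(p)$. It is unique by Step 2, and so these balls are nested.

Suppose $t_1>t_0$. The union of the $B_t(p)$ is then a ball $B$ of radius $n/t_1$ contained in $F=\{H\ge t_1\}$. By Step 2, a slightly larger concentric ball $D$ has $\partial D\cap\ov F=\emptyset$. As $s\nearrow t_1$ we have $E_s\to F$. By Lemma~\ref{lem:cpt} and \eqref{eq:dens}, $\partial D\cap\ov{E_s}=\emptyset$ for some $s<t_1$. This is a contradiction, so $t_1=t_0$.

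Finally, for every $s>t$ the set $E_s\cap B_t(p)$ is a union of disjoint balls of radius $n/s$. A ball cannot contain two disjoint balls of more than half its radius. Increasing $s$ in steps of ratio less than $2$, we see that $E_s\cap B_t(p)=B_s(p)$ for all $s>t$. So $B_t(p)$ determines $p$.
\end{proof}

\begin{corollary}\label{cor:spheres}
Let $(H,N)$ be admissible in $\Omega$, with $\Sigma$ totally disconnected.
\begin{enumerate}
\item If $B(x,2r)\subset\Omega$, then $\Sigma\cap B(x,r)$ has at most $C(n)$ points.
\item If $\Omega=\R^{n+1}$, then $\#\Sigma_++\#\Sigma_-\le2$ and $E_t=\bigcup_{p\in\Sigma_+}B_t(p)$ for all $t>0$. Each union $\bigcup_{t>0}B_t(p)$ is an open half-space or $\R^{n+1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For item 1, count the disjoint balls $B_t(p)$ with $t=4n/r$.

For item 2, an increasing union of balls with unbounded radii is a half-space or the whole space. The unions that belong to the points of $\Sigma_+$ and of $\Sigma_-$ are pairwise disjoint, so there are at most two. By Proposition~\ref{prop:sup}, $E_t$ is bounded for $t>0$, so it is a finite union of balls with disjoint closures.

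Suppose one of these balls is not a $B_t(p)$. Then $H$ has a finite essential supremum $M>t$ on it. For $s<M$ close to $M$, it contains a ball component $B$ of $E_s$. By \eqref{eq:cal}, $\frac{n+1}{n}s|B|=P(B)=\int_BH\le M|B|$, which is impossible.
\end{proof}

\section{Extension across the singular set: the case $n\ge3$.}\label{sec:high}

We return to the pair $(H,N)$ defined by $\cF$. For this pair, $\Sigma\subset\cS$.

\begin{lemma}\label{lem:ext}
The pair $(H,N)$ is admissible in an open set $\Omega$ under either of the following conditions.
\begin{enumerate}
\item For each $t\ne0$, $L_t$ has locally finite area in $\Omega$. Moreover, locally there are Lipschitz functions $\chi_k$ on $L_t$, with values in $[0,1]$ and vanishing near $\cS$, such that $\chi_k\to1$ pointwise and $\int_{L_t}|\nabla\chi_k|\to0$.
\item Locally in $\Omega$, one of the functions $H_\pm=\max\{\pm H,0\}$ satisfies $\int_{B(x,r)}H_\pm\le Cr^n$ for all small balls.
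\end{enumerate}
\end{lemma}

\begin{proof}
Assume condition 1. Insert the cutoffs of (S3) in \eqref{eq:calU}, first for $t=\pm1$. This shows that $H\in L^1_{\rm loc}(\Omega)$, and then that \eqref{eq:calU} holds in $\Omega$. The same cutoffs show that $E_t$ has locally finite perimeter, carried by $L_t$. Testing the first variation formula of $L_t$ with $\chi_kX$ gives \eqref{eq:stat}.

Assume condition 2, say for $H_+$. Then \eqref{eq:calU} and (S3) give $\cH^n(L_t\cap B(x,r))\le Cr^n$. By (S3) again, condition 1 holds.
\end{proof}

\begin{proposition}\label{prop:high}
If $n\ge3$, then $(H,N)$ is admissible in $\R^{n+1}$.
\end{proposition}

\begin{proof}
We verify condition 1 near $p\in\cS$. Fix $t\ne0$ and $R>0$ with $2|t|R\le1$. By (S1) there is a smooth $\eta\ge0$, supported in $B(p,R)$, equal to $1$ near $p$ and locally constant near $\cS$.

Put $g(s)=\int_s^{3R}r^{1-n}e^{|t|r}dr$. For $x_0\in B(p,R)$ and $\rho=|x-x_0|$, we have $g''-g'/\rho=g'(|t|-n/\rho)\ge0$ on $B(p,R)$. Therefore, on $L_t\cap B(p,R)$,
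\[
\Delta g(\rho)\le\Big(g''-\frac{g'}\rho\Big)|\nabla\rho|^2+\frac{ng'}{\rho}+|tg'|\le0 .
\]
Since $\cH^{n-2}(\cS)=0$, we can cover $K=\cS\cap{\rm spt}\,\eta$ by finitely many balls $B(x_i,r_i)$, with $x_i\in K$ and $\sum r_i^{n-2}<1/k$. Set
\[
\chi_k=\Big(1-\sum_i\frac{g(|x-x_i|)}{g(r_i)}\Big)_+ .
\]
This function is subharmonic on $L_t\cap B(p,R)$ and vanishes near $K$. As $g(r_i)\ge cr_i^{2-n}$, it tends to $1$ in $C^1$ on compact sets that miss $K$. The support of $\nabla\eta$ is such a set. Hence
\[
\int_{L_t}\eta^2|\nabla\chi_k|^2\le2\int_{L_t}\eta\chi_k|\nabla\eta||\nabla\chi_k|\longrightarrow0 .
\]
Let $\psi=\eta\chi_k$. The first variation formula for the field $\psi^2(x-p)$ gives
\[
(n-1)\int_{L_t}\psi^2\le2R\int_{L_t}\psi|\nabla\psi| .
\]
So $\int_{L_t}\psi^2\le C\int_{L_t}|\nabla\psi|^2$, which is bounded in $k$. Thus $L_t$ has finite area near $p$, and $\int_{L_t}|\nabla\chi_k|\to0$ near $p$ by the Cauchy--Schwarz inequality.
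\end{proof}

\section{Extension across the singular set: the case $n=2$.}\label{sec:three}

\begin{proposition}\label{prop:three}
If $n=2$, then the pair $(H,N)$ defined by $\cF$ is admissible in $\R^3$.
\end{proposition}

By condition 2 of Lemma~\ref{lem:ext}, this pair is admissible in $\R^3-Z$. We shall prove that $Z$ is uniformly thin at all scales, and deduce that condition 2 holds everywhere.

Fix $q=5/4$. Suppose a pair is admissible in $B(x,4r)$, with $\Sigma$ totally disconnected there. Then Corollary~\ref{cor:spheres} and Proposition~\ref{prop:sup} give
\begin{equation}\label{eq:W}
\int_{B(x,r)}|H|^q\le Cr^{7/4}.
\end{equation}
We call $x$ a \emph{Morrey point} of $H$ if $\limsup_{r\to0}r^{-7/4}\int_{B(x,r)}|H|^q<\infty$. The first two lemmas concern arbitrary admissible pairs in open subsets of $\R^3$.

\begin{lemma}\label{lem:reg}
If $x\in\partial E_t$ is a Morrey point, then $\partial E_t$ is an embedded analytic surface near $x$.
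\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cpt} to the functions $r_jH(x+r_j\,\cdot)$, with $r_j\to0$. We obtain an admissible pair $(H',N')$ in $\R^3$ with
\[
\int_{B(0,R)}|H'|^q\le CR^{7/4}\qquad\text{for all }R>0.
\]
The rescalings of $E_t$ converge to a calibrated set $K\supset\{H'>0\}$, and $\partial K$ is a stationary cone of multiplicity one. If $\partial K$ is a plane, Allard's theorem proves the lemma.

Suppose it is not. By Allard and Almgren \cite{AA}, the link of $\partial K$ is a finite geodesic net, balanced at its vertices, and it has at least one vertex. Let $\ell$ be the ray through a vertex. In a conical neighborhood of $\ell$, the boundary $\partial K$ consists of at least four half-planes. There $K$ is a union of alternate wedges $W_j$, each of angle less than $\pi$.

Cut from $W_1$ a prism of width $\ve$ along a fixed segment of $\ell$. This lowers the perimeter by at least $c\ve$ and removes a volume $O(\ve^2)$. By \eqref{eq:min}, $H'$ is unbounded above near every point of $\ell$. So the set $E=\{H'>1\}\subset K$ has $\ell\subset\partial E$.

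For large $R$, choose $y\in\ell$ with $|y|$ a fixed multiple of $R$, so that $B(y,2R)$ lies in the conical neighborhood. By \eqref{eq:cal},
\[
P(E;B(y,2R))+|E\cap B(y,2R)|\le C\int_{B(y,3R)}|H'|^q\le CR^{7/4}.
\]
Let $\psi\ge0$ be a cutoff supported in $B(y,2R)$, equal to $1$ on $B(y,R)$, with $|\nabla\psi|\le2/R$. Let $e\perp\ell$ be a unit vector with $x\cdot e\ge c\dist(x,\ell)$ on $W_j$. For $0<\ve<1$, use in \eqref{eq:stat} the field
\[
X=\psi\,\min\{x\cdot e/\ve,1\}\,e\quad\text{on }\ov W_j,\qquad X=0\quad\text{on the other wedges}.
\]
This is legitimate, since $X$ is a limit of smooth fields that vanish near $\ell$. Writing $e^T$ for the part of $e$ tangent to $\partial E$, we get
\[
\frac1\ve\int_{\partial E\cap\ov W_j\cap\{x\cdot e<\ve\}}\psi\,|e^T|^2\le C\ve R+CR^{3/4}.
\]
Add this inequality over all $j$, and over two linearly independent choices of $e$ for each $j$. The two values of $|e^T|^2$ have sum at least $c$. Hence
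\[
\frac1\ve\,P\big(E;B(y,R)\cap\{\dist(\cdot,\ell)<\ve\}\big)\le C\ve R+CR^{3/4}.
\]
By \eqref{eq:dens} along $\ell$, the left side is at least $cR$. The constants do not depend on $\ve$ or $R$. Taking $\ve$ small and then $R$ large gives a contradiction.
\end{proof}

The next proof uses conservation of force and torque, in the spirit of \cite{KKS}. That thin CMC tubes concentrate along geodesics is familiar from \cite{MaP}.

\begin{lemma}\label{lem:line}
Let $(H,N)$ be admissible in $B(0,12)$. Suppose that $\Sigma-Z$ is countable and that $\cH^1$-almost every point is a Morrey point. Then $Z\cap B(0,2)$ lies on a line or has at most $C_0$ points, where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
If every Morrey point of $Z\cap B(0,4)$ is isolated in $Z$, then $\cH^1(\Sigma\cap B(0,4))=0$, and Corollary~\ref{cor:spheres} applies. So let $x\in Z\cap B(0,4)$ be a Morrey point that is not isolated in $Z$. Note that $Z\subset\partial E_t$ for every $t$.

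\emph{Step 1: near $x$, the set $Z$ is an analytic arc.}
By Lemma~\ref{lem:reg}, $\partial E_0$ and $\partial E_1$ are ordered analytic graphs near $x$. Their difference $v\ge0$ has nonzero Hessian at $x$, because their mean curvatures differ. If, say, $\partial_2^2v>0$, then the zeros of $v$ lie on the analytic curve $\{\partial_2v=0\}$. So $Z$ lies on an analytic arc $\gamma$ near $x$.

In a ball of radius $r$ near $x$, the points at distance about $s$ from $\gamma$ are covered by $Cr/s$ balls of radius $s/8$. Summing \eqref{eq:W} over dyadic $s$ shows that \eqref{eq:W} holds for all balls in a neighborhood $V$ of $x$. Hence every $\partial E_t$ is analytic in $V$. It contains a subset of $\gamma$ accumulating at $x$, so it contains $\gamma$. Thus $Z\cap V=\gamma$. The nested sets $E_t$ have a common inner normal $\nu$ along $\gamma$.

\emph{Step 2: the blow-ups along $\gamma$ are tangent cylinders.}
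Let $y_j\in\gamma$ tend to $y\in\gamma$, and let $r_j\to0$. Consider a limit $(H',N')$ of the rescalings $r_jH(y_j+r_j\,\cdot)$. All points are Morrey points of $H'$. By \eqref{eq:lower}, $Z(H')$ contains the line $\ell$ through $0$ in the direction $\gamma'(y)$. The rescalings of $E_0$ tend to the half-space $\{z\cdot\nu(y)>0\}$.

So for $t\ne0$, the boundary of $\{H'>t\}$ is an analytic surface of mean curvature $t$ that contains $\ell$, with normal $\nu(y)$ along $\ell$. By uniqueness in the Cauchy--Kovalevskaya theorem, it contains the round cylinder with the same data. These cylinders cover almost all of $\R^3$, and therefore
\begin{equation}\label{eq:cyl}
H'(z)=\frac{2\,z\cdot\nu(y)}{\dist(z,\ell)^2}\quad\text{almost everywhere.}
\end{equation}
Points of $\Sigma-\gamma$ cannot accumulate at $x$. Otherwise, blowing up at their nearest points on $\gamma$ would give a point of $\Sigma(H')$ outside $\ell$. We shrink $V$ so that $\Sigma\cap V=\gamma$.

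By Proposition~\ref{prop:sup}, for large $t$ the set $E_t$ lies within distance $C/t$ of $\gamma$, locally in $V$. As $t\to\infty$, the set $t(E_t-y)$ converges to the solid unit cylinder with axis $\nu(y)+\R\gamma'(y)$. The boundaries converge as varifolds, and the convergence is locally uniform in $y\in\gamma$.

\emph{Step 3: $\gamma$ is straight and $\nu$ is constant.}
Multiplying \eqref{eq:stat} by $t$ gives
\begin{equation}\label{eq:force}
t\int_{\partial E_t}\dv_{E_t}X-t^2\int_{E_t}\dv X=0 .
\end{equation}
Cut the tube $E_t$ into pieces of length $1/t$ and let $t\to\infty$. On the unit circle of $(\gamma')^\perp$ we have
\[
\int\big(\dv X-\omega\cdot\nabla_\omega X\big)\,d\omega-\pi\dv X=\pi\,\gamma'\cdot\nabla_{\gamma'}X .
\]
So $\int_\gamma\gamma'\cdot\nabla_{\gamma'}X=0$ for every $X\in C^1_c(V)$. Hence $\gamma$ is a segment, which we place on the $x_3$-axis.

Now let $i\in\{1,2\}$ and let $f$ be smooth with small support. Use in \eqref{eq:force} the field that equals $t\big(f(x_3)e_i-f'(x_3)x_ie_3\big)$ near the tube. The symmetric part of its derivative is $-f''(x_3)\,tx_i\,e_3\otimes e_3$. In the limit, the mean of $tx_i$ is $\nu_i$ on both the cross-sectional circle and the disk. We obtain $(2\pi-\pi)\int f''\nu_i\,dx_3=0$. Thus $\nu$ is an affine function of $x_3$. As $|\nu|=1$, it is constant.

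\emph{Step 4: continuation.}
By Cauchy--Kovalevskaya again, for $t\ne0$ the surface $\partial E_t$ agrees near $x$ with a round cylinder $\mathcal C_t$ through $\gamma$. By Lemma~\ref{lem:reg}, the singular set of $\partial E_t$ is closed and $\cH^1$-null. So it does not disconnect the connected surface $\mathcal C_t\cap B(x,8)$. Analytic continuation gives $\mathcal C_t\cap B(x,8)\subset\partial E_t$. Hence $H$ has the form \eqref{eq:cyl} in $B(x,8)\supset B(0,2)$, and there $Z$ lies on a line.
\end{proof}

We return to the foliation $\cF$. The next lemma will prevent the set $Z$ from disappearing in a limit. It needs no area bound for $L_t$.

\begin{lemma}\label{lem:clear}
Let $t>0$ and $0<r\le1/t$. If $E_t\cap B(z,2r)$ lies in a bounded set of perimeter less than $r^2$, then $E_t\cap B(z,r)=\emptyset$.
\end{lemma}

\begin{proof}
Let $F\subset B(z,2r)$ minimize perimeter among bounded sets that contain $E=E_t\cap B(z,2r)$. Then $P(F)<r^2$. Comparison with $F\cup B(y,s)$ gives $P(F;B(y,s))\le4\pi s^2$ for all balls.

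Let $B$ be a small ball in $B(z,2r)-\cS$, and let $F\triangle F'\Subset B$. If $L_t$ meets $B$, then it is a graph there, and its vertical translates have a unit normal field of divergence $-t$. So in all cases $P(E;B)\le P(E\cap F';B)+t|E-F'|$. It follows that
\[
P(F;B)\le P(F'\cup E;B)\le P(F';B)+P(E;B)-P(E\cap F';B)\le P(F';B)+t|F\triangle F'| .
\]
Thus $\partial F$ has generalized mean curvature at most $t$ in absolute value in $B(z,2r)-\cS$. By (S3) and the area bound, the same holds in $B(z,2r)$.

If $\partial F$ met $B(z,r)$, monotonicity would give $P(F)\ge\pi e^{-1}r^2>r^2$. The inclusion $B(z,r)\subset F$ is excluded by the isoperimetric inequality. So $|F\cap B(z,r)|=0$, and the open set $E_t$ misses $B(z,r)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
Fix $\lambda\in(0,\frac12)$ with the following property. Every subset of $\ov B(0,1)$ that lies on a line, or has at most $C_0$ points, is covered by at most $\lambda^{-3/2}$ open balls of radius $\lambda$. Call $B(x,r)$ \emph{good} if $Z\cap B(x,r)$ is covered by at most $\lambda^{-3/2}$ balls of radius $\lambda r$, and \emph{bad} otherwise. We shall show that all balls are good.

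Suppose that $B(x_0,r_0)$ is bad, and put $\kappa=100$. Given a small $\ve>0$, cover $Z\cap\ov B(x_0,\kappa r_0)$ by finitely many balls $B_i=B(x_i,r_i)$ with $\sum r_i<\ve r_0$. If some ball $B(x,r)$ contains balls of the cover with total radius greater than $r$, replace them by $B(x,r)$. After finitely many such steps,
\begin{equation}\label{eq:frost}
\sum_{B_i\subset B(x,r)}r_i\le r\qquad\text{for every ball }B(x,r).
\end{equation}

Define
\[
m(x,r)=\frac1r\sum\{r_i:B_i\cap B(x,\kappa r)\ne\emptyset\}.
\]
Consider the infimum of $m$ over the bad balls with $B(x,\kappa r)\subset B(x_0,\kappa r_0)$. It is less than $\ve$. It is positive, because bad balls meet $Z$ and the cover is finite. Choose a bad ball at which $m$ is less than twice the infimum. Rescale it to $B(0,1)$, and discard the $B_i$ that miss $B(0,\kappa)$. Then $m:=\sum r_i<2\ve$, and
\begin{equation}\label{eq:bad}
\sum\{r_i:B_i\cap B(y,\kappa s)\ne\emptyset\}\ge\frac{ms}2\qquad\text{for each bad }B(y,s)\text{ with }B(y,\kappa s)\subset B(0,\kappa).
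\end{equation}
Put
\[
Y=\bigcup_iB(x_i,2\kappa r_i),\qquad M(x,r)=\frac1m\sum_{B_i\subset B(x,2\kappa r)}r_i .
\]
Note that $M\le1$, and that $M(x,r)\le2\kappa r/m$ by \eqref{eq:frost}. In the assertions below, the constants do not depend on $\ve$.

\begin{assertion}\label{as:morrey}
For $x\in B(0,20)$ and $r\le\frac12$,
\[
\int_{B(x,r)-Y}|H|^q\le C\Big(1+\frac{M(x,r)}r\Big)r^{7/4}.
\]
\end{assertion}

\begin{proof}
For $s\le r$, let $Z_s$ be the set of points of $Z$ at distance at most $s$ from $B(x,r)-Y$. Let $\mathcal N(s)$ be the least number of balls of radius $s$ that cover $Z_s$.

Take a ball $B(y,s)$ of a minimal cover. Then $|y-x|\le3r$, so $B(y,\kappa s)\subset B(0,\kappa)$. There is also a point outside $Y$ within distance $2s$ of $y$. If $B_i$ meets $B(y,\kappa s)$, it follows that $2\kappa r_i\le(\kappa+2)s+r_i$, so $r_i\le s$. Hence
\[
B_i\subset B(y,(\kappa+2)s)\subset B(x,2\kappa r).
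\]
By minimality of the cover, the balls $B(y,(\kappa+2)s)$ have bounded overlap. So \eqref{eq:bad} shows that at most $CM/s$ balls of the cover are bad, where $M=M(x,r)$. Since $Z_{\lambda s}\subset Z_s$, we get
\[
\mathcal N(\lambda s)\le\lambda^{-3/2}\mathcal N(s)+CM/s,\qquad \mathcal N(r)\le C .
\]
Therefore $\mathcal N(s)\le C(1+M/r)(r/s)^{3/2}$ for $s=\lambda^jr$, $j\ge0$.

The points of $B(x,r)-Y$ with $\lambda s<\dist(\cdot,Z)\le s$ are covered by $C\mathcal N(s)$ balls of radius $\lambda s/4$ centered at such points. Estimate \eqref{eq:W} applies to each of these balls. The points with $\dist(\cdot,Z)>r$ are treated in the same way. Summing over $j$ proves the assertion, because $7/4>3/2$.
\end{proof}

Let $\zeta(s)=\max\{0,\min\{s,1\}\}$, and define
\[
\tilde\chi(x)=\min_i\zeta\Big(\frac{|x-x_i|}{\kappa r_i}-2\Big),\qquad
\chi(x)=\min_i\zeta\Big(\frac{|x-x_i|}{\kappa r_i}-3\Big).
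\]
Both vanish on $Y$, which contains $Z\cap B(0,\kappa)$, and $\tilde\chi=1$ on the support of $\chi$. Also $\chi\to1$ in $W^{1,1}_{\rm loc}$ as $\ve\to0$, because $\sum r_i^2\to0$.

\begin{assertion}\label{as:force}
For every $t$, we have $\int_{\partial E_t\cap B(0,19)}|\nabla\chi|\le Cm^{1/5}$, where the gradient is tangential.
\end{assertion}

\begin{proof}
Let $x_i\in B(0,20)$ and $B=B(x_i,5\kappa r_i)$. Assertion~\ref{as:morrey} gives $\int_{B-Y}|H|^q\le Cm^{-1}r_i^{7/4}$. By H\"older's inequality,
\[
\int_{B-Y}|H|\le Cm^{-4/5}r_i^2 .
\]
Next, $\int_B|\nabla\tilde\chi|\le Cr_i^2$. Indeed, the indices with $r_j>r_i$ contribute a gradient of at most $1/r_i$. The others contribute $C\sum r_j^2\le Cr_i^2$, by \eqref{eq:frost}.

Apply \eqref{eq:cal} to the product of $\tilde\chi$ with a cutoff in $B$. It shows that $\partial E_t\cap B(x_i,4\kappa r_i)\cap\{\tilde\chi=1\}$ has area at most $Cm^{-4/5}r_i^2$. Divide by $r_i$ and sum over $i$, using $\sum r_i=m$.
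\end{proof}

Now take a sequence $\ve_k\to0$, and mark the rescaled objects with the index $k$. By Assertion~\ref{as:morrey}, $\chi_kH_k$ is bounded in $L^q(B(0,19))$. Repeat the proof of Lemma~\ref{lem:cpt} with the test functions $\chi_k\vp$, the test fields $\chi_kX$ and the measures $\chi_kD1_{E^k_t}$. The additional terms are bounded by $\int|\nabla\chi_k|$ and by the integral in Assertion~\ref{as:force}, so they tend to zero.

Along a subsequence, we obtain an admissible pair $(H_\infty,N_\infty)$ in $B(0,19)$ with $\chi_kH_k\to H_\infty$ in $L^1_{\rm loc}$. For almost every $t$, the perimeter measures of $E^k_t$, weighted by $\chi_k$, converge to that of $\{H_\infty>t\}$. We may also assume that $Z_k\cap\ov B(0,19)$ converges in the Hausdorff distance to a set $Z_\infty$. Finally, we may assume that the probability measures $m^{-1}\sum r_i\delta_{x_i}$ converge to a finite measure $\mu$.

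\begin{assertion}\label{as:limit}
$Z_\infty\cap B(0,19)\subset Z(H_\infty)$, and $(H_\infty,N_\infty)$ satisfies the hypotheses of Lemma~\ref{lem:line}.
\end{assertion}

\begin{proof}
Let $z\in Z_\infty\cap B(0,19)$. Suppose that $H_\infty<t$ on a ball $B(z,4r)\subset B(0,19)$, where $t>0$ is generic and $r\le1/t$. Then both the volume and the $\chi_k$-weighted perimeter of $E^k_t$ in $B(z,3r)$ tend to zero. So the same is true of the volume and perimeter of $E^k_t\cup\bigcup_iB(x_i,4\kappa r_i)$ in $B(z,3r)$.

Intersect this set with $B(z,\rho_k)$, choosing $\rho_k\in(2r,3r)$ by the coarea formula. We obtain bounded sets that contain $E^k_t\cap B(z,2r)$ and whose perimeters tend to zero. By Lemma~\ref{lem:clear}, $E^k_t$ misses $B(z,r)$ for large $k$. This is impossible, because $Z_k$ meets that ball. Hence $z\in\Sigma_+(H_\infty)$, and by symmetry $z\in\Sigma_-(H_\infty)$.

Away from $Z_\infty$, Corollary~\ref{cor:spheres} bounds the number of points of $\Sigma(H_k)$ locally and uniformly. By Proposition~\ref{prop:sup}, $\Sigma(H_\infty)-Z_\infty$ is then locally finite in $B(0,19)-Z_\infty$. So $\Sigma(H_\infty)-Z(H_\infty)$ is countable.

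Finally, Assertion~\ref{as:morrey} gives, for small $r$,
\[
\int_{B(x,r)}|H_\infty|^q\le C\Big(1+\frac{\mu(\ov B(x,2\kappa r))}{r}\Big)r^{7/4}.
\]
A finite measure has finite upper $1$-density at $\cH^1$-almost every point. So $\cH^1$-almost every point is a Morrey point.
\end{proof}

By Lemma~\ref{lem:line}, $Z_\infty\cap\ov B(0,1)$ is covered by at most $\lambda^{-3/2}$ open balls of radius $\lambda$. For large $k$, the same balls cover $Z_k\cap B(0,1)$. This contradicts the choice of $B(0,1)$ as a bad ball.

Hence all balls are good for the original foliation. The proof of Assertion~\ref{as:morrey} now applies to every ball, with $Y=\emptyset$ and $M=0$, and gives \eqref{eq:W}. By H\"older's inequality, $\int_{B(x,r)}|H|\le Cr^2$. Lemma~\ref{lem:ext} completes the proof of Proposition~\ref{prop:three}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:R3} and~\ref{thm:Rn}.}\label{sec:end}

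By Propositions~\ref{prop:high} and~\ref{prop:three}, the pair $(H,N)$ is admissible in $\R^{n+1}$. The set $\Sigma\subset\cS$ is totally disconnected. Since $L_t=\partial E_t\cap U$ for $t\ne0$, Corollary~\ref{cor:spheres}, applied to $(H,N)$ and to $(-H,-N)$, proves items 1 and 2 of Theorem~\ref{thm:Rn}.

By Proposition~\ref{prop:mono}, no minimal leaf enters the balls bounded by the spheres. If these balls exhaust $\R^{n+1}$, there is nothing more to prove. Otherwise they exhaust zero, one or two open half-spaces. The boundary of such a half-space, minus $\cS$, is a leaf, because limits of plaques are plaques. Replace the spheres in each half-space by parallel hyperplanes. This gives a weak foliation of $U$ by minimal hypersurfaces that includes all the minimal leaves of $\cF$.

So we may assume that $H=0$. The leaves are then disjoint, by the maximum principle. In the proof of Lemma~\ref{lem:box}, the Harnack inequality gives $|\nabla v|\le Cv$, so $N$ is locally Lipschitz in $U$ (compare Solomon \cite{So}). A \emph{positive path} is a $C^1$ path $\beta$ in $U$ with $\beta'\cdot N>0$. A \emph{closed transversal} is a closed positive path.

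\begin{lemma}\label{lem:minim}
A leaf $L$ that meets no closed transversal lies in the boundary of a perimeter-minimizing subset of $\R^{n+1}$.
\end{lemma}

\begin{proof}
Let $E$ be the set of endpoints of positive paths that start on $L$. A positive path followed by a path in a leaf can be perturbed into a positive path with the same endpoints. So $E$ is an open union of leaves, and $E\cap L=\emptyset$ by hypothesis. Hence $L\subset\partial E$.

In each box, $E$ is empty, the whole box, or the region above a plaque. As in \eqref{eq:calU}, $E$ is therefore calibrated in $U$. By (S3), it has locally finite perimeter and is calibrated in $\R^{n+1}$. Now apply \eqref{eq:min}.
\end{proof}

A properly embedded leaf separates the simply connected set $U$, with $N$ pointing to one side. So it meets no closed transversal. For $n\le6$, every nonempty perimeter-minimizing boundary in $\R^{n+1}$ is a hyperplane \cite{Sim}. This proves item 3 of Theorem~\ref{thm:Rn}.

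It remains to remove the properness assumption for $n=2$. We combine Haefliger's idea of spanning a transversal by a disk with Rad\'o's observation that tangencies of minimal surfaces are saddles (see \cite{HMW}).

\begin{lemma}\label{lem:trans}
If $n=2$ and $H=0$, there are no closed transversals.
\end{lemma}

\begin{proof}
Suppose there is one. After a perturbation, it is a real-analytic Jordan curve. Span it by a conformal, harmonic, least-area map $f$ of the closed unit disk. This map is analytic up to the boundary \cite{Le} and has no boundary branch points \cite{GL}. By (S2), after a small translation the image of $f$ misses $\cS$, and its boundary is still a closed transversal.

Consider the continuous planar field
\[
X=(N\cdot\partial_1f,\ N\cdot\partial_2f).
\]
On the boundary circle it has a tangential component of constant sign, so it has degree $1$ there.

Let $z_0$ be a zero of $X$. Let $\rho$ be the signed distance to the plaque through $f(z_0)$, and put $v=\rho\circ f$. This function is analytic and vanishes at $z_0$ together with its gradient. Since the plaque is minimal and $f$ is conformal and harmonic,
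\[
|\Delta v|\le C(|v|+|\nabla v|).
\]
If $v\not\equiv0$, its leading Taylor term is therefore a harmonic polynomial $p_k$ of degree $k\ge2$. As $N$ is Lipschitz, $|N-\nabla\rho|\le C|\rho|$, and so
\[
X=\nabla p_k+O(|z-z_0|^k).
\]
Thus $z_0$ is an isolated zero of index $1-k<0$.

If instead $v\equiv0$, then $X$ vanishes near $z_0$. By this dichotomy, the interior of the zero set of $X$ is closed in the open disk. It is not the whole disk, so it is empty. Hence all zeros of $X$ are isolated and have negative index. This contradicts the boundary degree.
\end{proof}

By Lemmas~\ref{lem:minim} and~\ref{lem:trans}, every minimal leaf in $\R^3$ lies in a plane. These planes are parallel, because $\cS$ contains no line. So the closures of the leaves of $\cF$ are parallel planes, if any, together with at most two nested families of spheres. Each family shrinks to a point of $\Sigma$, and its curvatures are locally bounded away from that point. These planes and spheres form a weak CMC foliation of $\R^3-\Sigma$, and $\Sigma$ has at most two points. This proves Theorem~\ref{thm:R3}.\qed

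\end{document}
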